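\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\JP}{\langle P\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Loss of $L^p$ regularity on convex domains]{Maximal loss of $L^p$ regularity for the wave equation on smooth convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact $n$-dimensional manifold without boundary, the wave group at a fixed time loses at most $(n-1)|\frac1p-\frac12|$ derivatives on $L^p$. We show that this theorem does not extend to manifolds with smooth boundary, and we determine the exponent that replaces it. For every $n\ge2$ we construct a bounded convex $C^\infty$ domain in $\R^n$ on which the loss is exactly $n|\frac1p-\frac12|$, the amount given by Sobolev embedding. This holds for Dirichlet and Neumann conditions, all $1<p<\infty$, and all times $0<|t|\le1$. The local smoothing estimates known for closed manifolds also fail on this domain, and for large $p$ we find their sharp substitute.
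\end{abstract}

\maketitle

\section{Introduction}

Consider a compact Riemannian manifold $\Omega$ of dimension $n\ge2$, with smooth and possibly empty boundary, and the solution $u$ of the wave equation
\[
(\partial_t^2-\Delta)u=0,\qquad u|_{t=0}=f,\qquad \partial_tu|_{t=0}=0 .
\]
On $\partial\Omega$ we impose the Dirichlet or the Neumann condition. If $P=\sqrt{-\Delta}$ is defined with that condition, then $u=\cos(tP)f$. Our subject is the family of fixed time estimates
\begin{equation}\label{fixed}
\|\cos(tP)f\|_{L^p(\Omega)}\le C\,\|\JP^sf\|_{L^p(\Omega)},
\end{equation}
where $\JP=(1+P^2)^{1/2}$, $1<p<\infty$ and $s\ge0$.

One range of exponents requires no information about how waves travel, namely
\begin{equation}\label{trivial}
s\ge n\,\bigl|\tfrac1p-\tfrac12\bigr| .
\end{equation}
Indeed, for $p\le2$ the operator $\JP^{-s}$ then maps $L^p$ to $L^2$ by Sobolev embedding \cite{Va}, while $\cos(tP)$ is bounded on $L^2$, and $L^2\subset L^p$. Duality handles $p\ge2$.

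Without a boundary one can do better. Peral \cite{Pe} and Miyachi \cite{Mi} proved \eqref{fixed} on $\R^n$ for
\begin{equation}\label{free}
s\ge(n-1)\,\bigl|\tfrac1p-\tfrac12\bigr| ,
\end{equation}
and Seeger, Sogge and Stein \cite{SSS} proved it in the same range on closed manifolds. Behind the gain is the fact that a wave of frequency $\la$, emitted from a point, fills only a $\la^{-1}$ neighborhood of a hypersurface.

Much less is known in the presence of a boundary. The closest earlier work is that of Smith and Sogge \cite{SS94}, who extended the Euclidean $L^p$ theory to the Dirichlet problem outside a strictly convex obstacle. Hassell and Rozendaal \cite{HR} treat coefficients of limited smoothness, but they need more than the Lipschitz regularity that results from doubling $\Omega$ across its boundary. Inside strictly convex domains, caustics cause a loss in the Strichartz and dispersive estimates. See Ivanovici \cite{Iv}, Ivanovici, Lebeau and Planchon \cite{ILP}, and, for Neumann conditions, Ivanovici and S\'anchez Sanz \cite{IS}. Those losses come from the concentration of a wave emitted from a point, whereas \eqref{fixed} with $p<2$ limits its spreading. To our knowledge, it has remained open where between \eqref{free} and \eqref{trivial} the threshold for general smooth boundaries lies. We show that it is \eqref{trivial}.

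\begin{theorem}\label{main}
For every $n\ge2$ there is a bounded convex domain $\Omega\subset\R^n$ with $C^\infty$ boundary and the following property. Let $0<|t|\le1$, $1<p<\infty$ and $s\ge0$, and impose either Dirichlet or Neumann conditions. Then \eqref{fixed} holds if and only if $s\ge n|\frac1p-\frac12|$.
\end{theorem}

The same conclusion follows for $e^{itP}$, since $e^{-itP}$ is its complex conjugate. The boundary of our domain contains a flat piece, at whose edge it is flat to infinite order. We make no claim about boundaries that have contact of finite order with their tangent lines.

We next consider the local smoothing estimates introduced by Sogge \cite{So},
\begin{equation}\label{ls}
\|\cos(tP)f\|_{L^p([0,1]\times\Omega)}\le C\,\|\JP^sf\|_{L^p(\Omega)} .
\end{equation}
On closed manifolds, Beltran, Hickman and Sogge \cite{BHS} proved \eqref{ls} for $p\ge\frac{2(n+1)}{n-1}$ and $s>(n-1)(\frac12-\frac1p)-\frac1p$. This too can fail when there is a boundary.

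\begin{theorem}\label{lsthm}
Let $\Omega$ be the domain of Theorem \ref{main}, with either boundary condition, and let $2<p<\infty$ and $s\ge0$. If \eqref{ls} holds, then $s\ge n(\frac12-\frac1p)-\frac1p$. The converse is true if $p\ge\max\bigl(4,\frac{2(n+2)}{n-1}\bigr)$.
\end{theorem}

Our construction resembles in part the method by which Blair, Smith and Sogge \cite{BSS12} prove Strichartz estimates for the Schr\"odinger equation near a boundary, which goes back to \cite{SS07,BSS09}. They localize the solution to directions at angle about $\theta$ from the boundary, and follow each piece through a sequence of time slabs, each containing essentially one reflection. The localization gains a power of $\theta$, and that gain pays for the number of slabs. We also follow a wave at angle $\theta$ through such slabs, but the balance goes in the opposite direction. The losses from successive slabs add in an estimate with $L^2$ data, but in \eqref{fixed} they can multiply. The power of $\theta$, in contrast, enters only once.

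To exploit this we build a convex arc that reflects a wave $2N$ times at angle $\theta$. Each pair of reflections turns one wave front into about $K$ fronts, with amplitudes smaller by $K^{-1/2}$, and so multiplies the $L^1$ norm by about $K^{1/2}$. The arc is $C^m$ close to a segment once $\theta\le K^{-30m}$, and this exponent does not depend on $N$. We take $N$ much larger than $m$, and $K^N$ slightly smaller than $\la$. The total growth is then nearly $\la^{1/2}$, which is the gap between \eqref{free} and \eqref{trivial} at $p=1$.

Several ingredients are borrowed. Producing expansion by strongly focusing mirrors is Bunimovich's defocusing mechanism \cite{Bu}. The generating function \eqref{G} is that of Bialy and Mironov \cite{BM}. The expansion of a wave in Lagrangian states indexed by words is as in Anantharaman \cite{An} and Nonnenmacher and Zworski \cite{NZ}, and overlaps of fronts are controlled by C\'ordoba's $L^2$ argument \cite{Co}. Unwanted parts of the wave are removed by averaging over very small displacements of the boundary.

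Section 2 describes the arc and reduces Theorem \ref{main} to a statement at one frequency. Section 3 introduces angularly localized waves and treats a single reflection. Section 4 iterates the reflections, and Section 5 proves the lower bound. Theorem \ref{lsthm} is deduced in Section 6.

Points of $\R^n$ are written $(x,z)$ with $x\in\R^2$ and $z\in\R^{n-2}$, and we identify $\R^2$ with $\{z=0\}$. If $n=2$, then $z$ and its dual variable are omitted. There are two large integers, $m$ and $K$, and $o(1)$ refers to $K\to\infty$ with $m$ fixed. Constants in $\lesssim$ and $O(\cdot)$ may depend on $n$, $m$ and orders of differentiation, but not on $K$. We write $A\lessapprox B$ if $A\lesssim\theta^{-C}B$ for some $C$ \emph{depending only on $n$}. A quantity is \emph{negligible} if it and its derivatives are $O(K^{-L})$ for every $L$.

\section{Preliminary reductions}

Let $m$ be large in terms of $n$, and $K$ large in terms of $m$. We set
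\begin{equation}\label{param}
N=m^3,\quad \ell=\frac{2^{-m}}{100N},\quad \theta=K^{-30m},\quad r=\theta K^{-20},\quad \la=K^N\theta^{-m},\quad R_0=\frac{\ell}{2\sin\theta}.
\end{equation}
Thus $\la$ is a fixed power of $K$, and $\theta^{-m}\le\la^{30/m}$.

Let $e(\psi)=(\cos\psi,\sin\psi)$ and $\nu(\psi)=(\sin\psi,-\cos\psi)$. A function $h(\psi)$ with $R=h+h''>0$ is the support function of the convex arc $X=h\nu+h'e$. Since $X'=Re$, this arc has unit tangent $e$, outer normal $\nu$, and radius of curvature $R$. Our arc is a perturbation of the circle $h=R_0$ near the points
\[
X_i=R_0\nu(\psi_i),\qquad \psi_i=2i\theta,\qquad 0\le i\le2N .
\]
Note that $X_{i+1}-X_i=\ell e(\alpha_i)$, where $\alpha_i=(2i+1)\theta$.

Fix the following real functions of one variable.
\begin{itemize}
\item An even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$.
\item A function $q\in C_c^\infty(\R)$ with $q(\sigma)=\sigma^2/8$ on $[-2,2]$ and $-\frac18\le q''\le\frac14$. To obtain it, choose $q''$ even with $\int_0^\infty q''\,d\sigma=\int_0^\infty\sigma q''\,d\sigma=0$.
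\item A smooth $V$ of period $1$ with $|V''|\le\frac1{100}$, and $V(\sigma)=\eps\sigma^2/2$ on $[-\frac14,\frac14]$. Here $\eps>0$ is an absolute constant.
\end{itemize}
Put $J=\lfloor\eps K/100\rfloor$. Let $W\ge0$ have bounded derivatives of all orders, vanish within distance $\frac18$ of $\{1,\dots,J\}$, and equal $1$ at distance at least $\frac15$ from that set. Let $\mu=K/(\la\ell r^2)$. For $\omega=(\omega_1,\omega_3,\dots,\omega_{2N-1})\in[-1,1]^N$, define
\[
H_i(\sigma)=
\begin{cases}
K^6q(K^{-3}\sigma)+\chi(\tfrac12K^{-3}\sigma)\bigl(V(\sigma)+\omega_i\mu W(\sigma)\bigr),& i\text{ odd},\\[2pt]
-(1-4K^{-1})\,K^6q(K^{-3}\sigma),& i\text{ even}.
\end{cases}
\]
Let $\Gamma^\omega$ be the arc whose support function, for $-\theta\le\psi\le(4N+\frac12)\theta$, is
\begin{equation}\label{h}
h(\psi)=R_0\Bigl(1+c_0\theta^2\chi(4\psi/\theta)+r^2\sum_{i=1}^{2N}H_i\bigl(2(\psi-\psi_i)/r\bigr)\Bigr).
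\end{equation}
Here $c_0>0$ is a small absolute constant, and its term serves only to put $X_0$ inside the domain. The term $H_i$ is supported where $|\psi-\psi_i|\lesssim rK^3\ll\theta$, and we call this part of the arc the $i$-th \emph{mirror}. On it $R=R_0(1+4H_i''+r^2H_i)$. Hence, on the whole arc,
\[
R_0/K\le R\le3R_0,\qquad |\partial_\psi^jR|\lesssim R_0r^{-j}.
\]
So $\Gamma^\omega$ is convex and has length at most $10N\ell$. Differentiation in arclength is $R^{-1}\partial_\psi$, and the curvature $R^{-1}$ satisfies
\begin{equation}\label{curv}
|(R^{-1}\partial_\psi)^jR^{-1}|\lesssim (K/R_0)^{j+1}(K/r)^j\lesssim\theta K^{1+22j}\le K^{1-8m},\qquad 0\le j\le m .
\end{equation}

We call a bounded smooth domain $\Omega\subset\R^n$ \emph{admissible} for $\Gamma^\omega$ if, in the ball of radius $2$ about $X_0$, it coincides with $\{x_2>Y(x_1)\}$. Here $Y$ is to be a smooth convex function whose graph contains $\Gamma^\omega$, with $\arctan Y'\le(4N+\frac34)\theta$. All estimates below are uniform in $\omega$ and in the admissible domain.

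\begin{proposition}\label{single}
Fix the boundary condition and a sufficiently large $m$. For all sufficiently large $K$ there is an $\omega$ with the following property. If $\Omega$ is admissible for $\Gamma^\omega$ and $2^{-m}\le T\le1$, then some $f\in C_c^\infty(\Omega)$ satisfies
\begin{gather}
\|f\|_{L^p}+\la^{-2n}\|(1-\Delta)^nf\|_{L^p}\le\theta^{-m}\la^{-n/p},\qquad1\le p\le2,\label{data}\\
\|\cos(TP)f\|_{L^1(\Omega)}\ge\theta^m\la^{-n/2}.\label{lower}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{single}]
We apply the proposition for each large $m$, with Dirichlet conditions for even $m$ and Neumann conditions for odd $m$. A subscript $m$ marks the corresponding parameters. Regard the curvature of the $m$-th arc as a function of arclength. It equals $1/R_0$ near both ends. Extend it by this constant, and cut it off smoothly within distance $\ell/16$ beyond each end. The added pieces turn the tangent by at most $\theta_m/8$ each. After translation we obtain a function $\kappa_m\ge0$ supported in $(-2^{1-m},-2^{-m})$.

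By \eqref{curv} we may choose $K_m$ recursively so that $\theta_m$ decreases and
\[
\|\kappa_m\|_{C^m}\le2^{-m},\qquad \int\kappa_m\le2^{-m}\theta_{m-1}.
\]
Then $\kappa=\sum\kappa_m$ is smooth on $\R$. Consider the curve with curvature $\kappa$ that passes horizontally through the origin at parameter $0$. It is the graph of a smooth convex function $Y$ with small slope. Let $\Theta$ be smooth, convex and nondecreasing, equal to zero on $(-\infty,25]$, and not identically zero. Set
\[
\Omega=\bigl\{(x,z):\ Y(x_1)-x_2+\Theta(|x|^2+|z|^2)<0\bigr\}.
\]
The defining function is smooth and convex, takes negative values, and tends to $+\infty$ at infinity. Hence $\Omega$ is bounded, convex and smooth. Beyond the $m$-th arc the curve turns by at most $\theta_m/4$. So for every $m$, a rigid motion makes $\Omega$ admissible for that arc.

We have already seen that \eqref{trivial} is sufficient. Suppose that \eqref{fixed} holds at $t=\pm T$, with $0<T\le1$ and $s<n|\frac1p-\frac12|$. By duality we may take $p<2$. The semigroup $e^{-\tau\JP^2}$ is contractive on $L^p$, so the moment inequality \cite[\S6.6]{Ha} holds:
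\[
\|\JP^sf\|_{L^p}\le C\,\|f\|_{L^p}^{1-s/2n}\,\|(1-\Delta)^nf\|_{L^p}^{s/2n}.
\]
Since $\Omega$ is bounded, \eqref{data} and \eqref{lower} now give
\[
\la_m^{\,n(1/p-1/2)-s}\le C\,\theta_m^{-2m}\le C\,\la_m^{60/m}
\]
for all large $m$ of the appropriate parity, with $C$ independent of $m$. This is impossible.
\end{proof}

The proof of Proposition \ref{single} occupies Sections 3--5. We first record the geometry that it uses. Let
\[
Z_i(t)=X_i+(t-i\ell)e(\alpha_i),\qquad \varrho=rK^{5/4},\qquad t_0=0,\qquad t_i=(i+\tfrac18)\ell\quad(1\le i\le 2N).
\]
The $i$-th reflection will take place in the time slab $[t_{i-1},t_i]$.

\begin{lemma}\label{geom}
Let $\Omega$ be admissible, and let $1\le i\le 2N$.
\begin{enumerate}
\item[(a)] For $|t|\le2$ and all $j$, the first coordinate of $Z_j(t)$ is $t+O(\theta^2)$.
\item[(b)] The points $Z_i(t_i)$, the points $Z_0(t)$ with $-K^{-1}\le t\le0$, and the points $Z_{2N}(t)$ with $t_{2N}\le t\le1$ lie inside $\Omega$. The points $Z_i(t_{i-1})$ and $Z_{i-1}(t_i)$ lie outside. All are at distance $\gtrsim\theta$ from $\partial\Omega$.
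\item[(c)] Let $t\in[t_{i-1},t_i]$. If $(x,z)\in\partial\Omega$ is within $2\varrho$ of $Z_{i-1}(t)$ or $Z_i(t)$, then $x=X(\psi)$ with $|\psi-\psi_i|\lesssim K\varrho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\alpha_j=O(\theta)$. Since $X_j\cdot e(\alpha_j)=-\ell/2$, the signed distance from $Z_j(t)$ to the circle $|x|=R_0$ is
\[
(1+o(1))\,\theta\ell^{-1}(t-j\ell)(t-(j+1)\ell).
\]
The mirrors displace the circle radially by $O(R_0r^2K^6)=O(\theta K^{-34})$. The term with $c_0$ acts only where $|x_1|\le\ell/3$. It moves the circle outward by at most $\theta\ell/2$, and by exactly $c_0R_0\theta^2$ where $|x_1|\le\ell/10$. Beyond the last mirror, the inclination of $Z_{2N}$ exceeds that of the boundary by at least $\theta/4$. These facts give (b).

They also show that $|t-i\ell|\le K^{-1}$ in (c), so that $x=X(\psi)$ with $|\psi-\psi_i|\le\theta/2$. For $j\in\{i-1,i\}$, the signed distance from $X(\psi)$ to the line traced by $Z_j$ is $X(\psi)\cdot\nu(\alpha_j)-R_0\cos\theta$. This is $O(\varrho)$ at $\psi_i$. Its derivative $R\sin(\alpha_j-\psi)$ has modulus $\gtrsim K^{-1}$ for $|\psi-\psi_i|\le\theta/2$, and (c) follows.
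\end{proof}

\section{Angular localization and a single reflection}

Let $k\in[\la,2\la]$ and $\Lambda=k\ell r^2$. By a \emph{symbol} we mean a function $a(\xi,k)$ or $a(\xi,\xi',k)$, supported where the real variables $\xi,\xi'$ are $O(K^3)$, such that
\[
|\partial_{\xi,\xi'}^{\,j}(\la\partial_k)^la|\lesssim K^{|j|+l}.
\]
We use stationary phase \cite[\S7.7]{Ho} in the following form. Suppose that the real function $\Phi(\xi,\xi')$ has bounded derivatives of every order $\ge2$, and that $|\partial_\xi^2\Phi|\gtrsim1$. Let $\xi_c(\xi')$ be its critical point in $\xi$. For a symbol $a$ we then have, up to a negligible error,
\begin{equation}\label{sp}
\begin{gathered}
\Lambda^{1/2}\int e^{i\Lambda\Phi}a\,d\xi=e^{i\Lambda\Phi(\xi_c,\xi')}\,\tilde a(\xi',k),\\
\tilde a=e^{\pm i\pi/4}\bigl(2\pi/|\partial_\xi^2\Phi|\bigr)^{1/2}a\big|_{\xi=\xi_c}+O(\la^{-1/2}).
\end{gathered}
\end{equation}
Here $\tilde a$ is a symbol, supported where $(\xi_c,\xi')$ lies in the projection of the support of $a$. Indeed, successive terms of the expansion gain a factor $K^2/\Lambda$, and the derivatives of $\xi_c$ are bounded. Since $K^3/\Lambda\le\la^{-1/2}$, the same is true with $\Lambda/K$ in place of $\Lambda$.

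Fix a nonzero $b\in C_c^\infty((1,2))$. A \emph{beam on side $i$} is a solution of the wave equation on $\R\times\R^n$ of the form
\begin{equation}\label{beam}
U=\la^{-1}\iiint e^{ik(x\cdot e(\alpha)+z\cdot\eta-t\langle\eta\rangle)}\,e^{ikS(\alpha)}a(\xi,k)\;b(k/\la)\,\chi(|\eta|/r)\,d\xi\,d\eta\,dk ,
\end{equation}
where $\eta\in\R^{n-2}$, $\alpha=\alpha_i+r\xi$, and
\begin{equation}\label{S}
S(\alpha)=(i+\tfrac12)\ell+R_0r\xi\cos\theta+\ell r^2\phi(\xi).
\end{equation}
We require that $a$ be a symbol supported where $|\xi|\lesssim K$. The real function $\phi$, called the phase of the beam, must satisfy $|\phi(0)|\lesssim K^2$, $|\phi'(0)|\lesssim K$, and $|\phi^{(j)}|\lesssim1$ for $j\ge2$. We refer to $e^{ikS}a$ as the amplitude of $U$. Let
\[
\chi_i(t,x,z)=\chi\bigl(|(x,z)-Z_i(t)|/\varrho\bigr).
\]

\begin{lemma}\label{loc}
If $U$ is a beam on side $i$, then $(1-\chi_i)U$ is negligible in every Sobolev norm on $[-2,2]\times\R^n$.
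\end{lemma}

\begin{proof}
Use $\Xi=k(e(\alpha),\eta)$ as the variable of integration. The full phase is $\Xi\cdot((x,z)-Z_i(t))+k\Psi$, where $\Psi=Z_i(t)\cdot e(\alpha)+S(\alpha)-t\langle\eta\rangle$. On the support of the integrand,
\[
\partial_\alpha\Psi=R_0\bigl(\cos\theta-\cos(\theta+r\xi)\bigr)-(t-i\ell)\sin(r\xi)+\ell r\phi'(\xi)=O(rK).
\]
Also $\partial_\eta\Psi=O(r)$ and $\Psi=O(r^2K^2)$. Thus $\nabla_\Xi(k\Psi)=O(rK)$, which is much smaller than $\varrho$. Each further $\Xi$ derivative, of this gradient or of the remaining factors, costs at most $K/(\la r)$. At distance $d\ge\varrho$ from $Z_i(t)$, each integration by parts therefore gains $K/(\la rd)$.
\end{proof}

We turn to reflection in the $i$-th mirror. Write $\alpha=\alpha_{i-1}+r\xi$ and $\alpha'=\alpha_i+r\xi'$, and put
\[
\sigma=\xi+\xi',\qquad \psi=\tfrac12(\alpha+\alpha')=\psi_i+\tfrac12r\sigma,\qquad \beta=\tfrac12(\alpha'-\alpha)=\theta+\tfrac12r(\xi'-\xi).
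\]
Then $e(\alpha)-e(\alpha')=2\nu(\psi)\sin\beta$. The generating function of the reflection is
\begin{equation}\label{G}
G^\omega(\alpha,\alpha')=2h(\psi)\sin\beta .
\end{equation}
Let $d_i=1$ for odd $i$, and $d_i=K^{-1}$ for even $i$.

\begin{lemma}\label{refl}
There is a function $c_i(\xi,\xi',k,\omega_i)$, supported where $|\xi|,|\xi'|\le K^3$, whose derivatives of all orders in $(\xi,\xi',k/\la,\omega_i)$ are bounded, such that the following hold. For even $i$ there is no dependence on $\omega$.
\begin{enumerate}
\item[(a)] For $|\xi|\le K^3/8$, the function
\[
e^{ikx\cdot e(\alpha)}+(d_i\Lambda)^{1/2}\int e^{ik(x\cdot e(\alpha')+G^\omega(\alpha,\alpha'))}c_i\,d\xi'
\]
has negligible Dirichlet (respectively Neumann) data at the points $X(\psi_*)$ with $|\psi_*-\psi_i|\le rK^3/16$.
\item[(b)] For $|\xi|,|\xi'|\le K^3/2$ we have $c_i=\mp e^{-i\pi/4}c_i^0+O(\la^{-1/2})$, where $c_i^0$ is positive and comparable to $1$. The sign depends only on the boundary condition.
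\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_*=\psi_i+r\sigma_*/2$. Set $x=X(\psi_*)$ and divide by $e^{ikx\cdot e(\alpha)}$. The phase in the integral becomes
\[
\Lambda\Phi=2k\sin\beta\,\bigl(h(\psi)-X(\psi_*)\cdot\nu(\psi)\bigr)=2k\sin\beta\int_{\psi_*}^\psi R(y)\sin(\psi-y)\,dy .
\]
For $|\xi|,|\xi'|\le K^3$ and $|\sigma_*|\le2K^3$ we have $\sin\beta/\sin\theta=1+O(K^{-17})$. Therefore
\[
\Phi=\int_{\sigma_*}^\sigma\bigl(\tfrac14+H_i''(y)\bigr)(\sigma-y)\,dy+O(K^{-11}),
\]
and the error bound holds for all derivatives. In this range $\frac14+H_i''$ equals $K^{-1}$ for even $i$, and $\frac12+V''+o(1)$ for odd $i$.

Thus $\partial_{\xi'}^2\Phi/d_i\approx1$, and the higher $\xi'$ derivatives of $\Phi/d_i$ are bounded. The only critical point is $\xi'=\sigma_*-\xi$, and the critical value is exactly $0$. The region $|\sigma-\sigma_*|\ge1$ contributes a negligible amount. On the remaining region, all derivatives of $\Phi/d_i$ in $(\xi,\xi',\sigma_*,\omega_i)$ are bounded.

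By stationary phase, the Dirichlet condition takes the form
\[
1+\sum_{j\ge0}(d_i\Lambda)^{-j}L_jc_i\sim0 .
\]
The $L_j$ are differential operators in $\xi'$ whose coefficients have bounded derivatives, and $L_0$ is multiplication by $e^{i\pi/4}(2\pi d_i/\partial_{\xi'}^2\Phi)^{1/2}$. We solve recursively in powers of $(d_i\Lambda)^{-1}$, take an asymptotic sum, and multiply by $\chi(2\xi/K^3)\chi(2\xi'/K^3)$. This cutoff equals $1$ near the critical points that occur in (a).

For the Neumann condition, divide also by $ik\,\nu(\psi_*)\cdot e(\alpha)$. The integrand then has the extra factor $\sin(\psi_*-\alpha')/\sin(\psi_*-\alpha)$. This factor has bounded derivatives and equals $-1$ at the critical point, so the same argument applies.
\end{proof}

Let $U$ be a beam on side $i-1$. We define $\cR_i^\omega U$ by the integral \eqref{beam}, with $(\xi',\alpha')$ in place of $(\xi,\alpha)$, and with the amplitude
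\begin{equation}\label{Ramp}
(d_i\Lambda)^{1/2}\int e^{ik(S(\alpha)+G^\omega(\alpha,\alpha'))}\,c_i\,a\,d\xi .
\end{equation}
To evaluate this, we expand $\sin\beta$ about $\theta$. For $\omega=0$ we get
\[
G^0=\ell+R_0r(\xi'-\xi)\cos\theta+\ell r^2g_i,\qquad g_i=-\tfrac18(\xi'-\xi)^2+H_i(\sigma)\big|_{\omega=0}+E_i .
\]
For $|\xi|,|\xi'|\le2K^3$, the error $E_i$ and all its derivatives are $O(rK^9/\theta)=O(K^{-11})$. We cut $E_i$ off outside the support of $c_i$, keeping these bounds. On that support,
\begin{equation}\label{g}
g_i=\begin{cases}
\frac12\xi\xi'+V(\xi+\xi')+E_i,& i\text{ odd},\\[2pt]
-\frac14(\xi^2+\xi'^2)+\frac1{2K}(\xi+\xi')^2+E_i,& i\text{ even}.
\end{cases}
\end{equation}
From now on \eqref{g} defines $g_i$ on all of $\R^2$.

The dependence on $\omega$ can be placed in the symbol. We have $e^{ikG^\omega}c_i=e^{ikG^0}\tilde c_i$, where $\tilde c_i=c_i$ for even $i$, and
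\begin{equation}\label{ctilde}
\tilde c_i=\exp\Bigl(i\,\omega_iK\,\frac{k\sin\beta}{\la\sin\theta}\,W(\xi+\xi')\Bigr)\,c_i\qquad\text{for odd }i .
\end{equation}
This is a symbol, uniformly in $\omega_i$. Suppose that $|\phi''+\partial_\xi^2g_i|\gtrsim1$. Then \eqref{sp} applies to \eqref{Ramp} with $\Phi=\phi+g_i$. Provided that the resulting symbol is supported where $|\xi'|\lesssim K$, it shows that, up to a negligible error,
\begin{equation}\label{isbeam}
d_i^{-1/2}\,\cR_i^\omega U\ \text{ is a beam on side $i$, with phase }\ \operatorname{crit}_\xi\bigl(\phi(\xi)+g_i(\xi,\xi')\bigr).
\end{equation}
Here $\operatorname{crit}$ denotes the critical value.

We compare beams with true solutions through the pairing
\[
[u,v](t)=\int_\Omega\bigl(u\,\partial_t\bar v-\partial_tu\,\bar v\bigr)\,dx\,dz .
\]
It is constant in $t$ when $u$ and $v$ both solve the wave equation with the boundary condition.

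\begin{lemma}\label{slab}
Let $U$ be a beam on side $i-1$ for which \eqref{isbeam} holds. Let $v$ solve the wave equation in $\Omega$ with the boundary condition, with Cauchy data bounded in $H^1\times L^2$ by a power of $\la$. Then
\[
[\chi_{i-1}U,v](t_{i-1})-[\chi_i\cR_i^\omega U,v](t_i)
\]
is negligible.
\end{lemma}

\begin{proof}
Let $w=\chi_{i-1}U+\chi_i\cR_i^\omega U$ on $[t_{i-1},t_i]\times\Omega$. By Lemma \ref{loc}, $(\partial_t^2-\Delta)w$ is negligible. By Lemma \ref{geom}(c), the support of $w$ meets $\partial\Omega$ only at points covered by Lemma \ref{refl}(a). The normal has no $z$ component there, so the boundary data of $w$ are negligible. Subtracting a negligible function, constructed in boundary normal coordinates near the mirror, we make the boundary condition exact. Green's formula then shows that $\frac d{dt}[w,v]$ is negligible. Finally, by Lemma \ref{geom}(b), $\chi_i$ vanishes on $\Omega$ at time $t_{i-1}$, and $\chi_{i-1}$ vanishes on $\Omega$ at time $t_i$.
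\end{proof}

\section{Repeated reflections}

The initial wave $U_\emptyset$ is the beam on side $0$ with $a=\chi(\xi/K)$ and $S(\alpha)=-X_0\cdot e(\alpha)=R_0\sin\alpha$. It is focused at $X_0$ at time $0$. Its phase is $-\xi^2/4+F_\emptyset$. After a cutoff outside the support of $a$, the function $F_\emptyset$ and all its derivatives are $O(K^{-11})$.

The later phases are indexed by words $\gamma=(j_1,\dots,j_l)$, with $l\le N$ and letters in $\{1,\dots,J\}$. They have the form $\phi_\gamma=-\xi^2/4+F_\gamma$. To obtain $\phi_{\gamma j}$ we apply the rule \eqref{isbeam} twice, with $V(\sigma)$ replaced by $\frac\eps2(\sigma-j)^2$. These two functions agree for $|\sigma-j|\le\frac14$. Explicitly, $F_{\gamma j}(\xi')$ is the critical value in $(\xi,\zeta)$ of
\begin{equation}\label{Psi}
\begin{split}
\Psi_{\gamma j}={}&F_\gamma(\xi)-\tfrac14(\xi-\zeta)^2+\tfrac\eps2(\xi+\zeta-j)^2+\tfrac1{2K}(\zeta+\xi')^2\\
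&+E_{2l+1}(\xi,\zeta)+E_{2l+2}(\zeta,\xi').
\end{split}
\end{equation}
Let $I=[-K^{3/2},K^{3/2}]$.

\begin{lemma}\label{phases}
The critical point in \eqref{Psi} exists and is unique. Moreover:
\begin{enumerate}
\item[(a)] $F_\gamma''=O(K^{-1})$, the higher derivatives of $F_\gamma$ are bounded, and $|F_\gamma'|\le2J/K$ on $[-J,J]$.
\item[(b)] If $|\xi'|\le J$, the critical point lies within $\frac1{25}$ of $(j/2,j/2)$.
\item[(c)] If $\gamma\ne\tilde\gamma$ have length $l$, and the last position at which they differ is the $i$-th, then
\[
|F_\gamma'-F_{\tilde\gamma}'|\gtrsim K^{i-l-1}\quad\text{on }I .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on the length. Given (a) for $\gamma$, the Hessian of $\Psi_{\gamma j}$ in $(\xi,\zeta)$ is everywhere $Q+O(K^{-1})$, where
\[
Q=\begin{pmatrix}\eps-\frac12&\eps+\frac12\\[2pt] \eps+\frac12&\eps-\frac12\end{pmatrix}.
\]
The eigenvalues of $Q$ are $2\eps$ and $-1$. Hence the gradient in $(\xi,\zeta)$ is a diffeomorphism of $\R^2$, and its inverse has Lipschitz constant at most $1/\eps$. So there is a unique critical point. Its derivatives in $\xi'$ are bounded, and
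\begin{equation}\label{dcrit}
\frac{d}{d\xi'}\binom\xi\zeta=-\frac1K\,Q^{-1}\binom01+O(K^{-2}),\qquad
F_{\gamma j}'(\xi')=\frac{\zeta+\xi'}K+\partial_{\xi'}E_{2l+2}(\zeta,\xi').
\end{equation}
For $|\xi'|\le J$, the gradient of $\Psi_{\gamma j}$ at $(j/2,j/2)$ has norm at most $4J/K\le\eps/25$. This proves (b), and then \eqref{dcrit} gives (a) for $\gamma j$. It also shows that the critical point has $\xi\in I$ whenever $\xi'\in I$.

For (c), fix $\xi'\in I$, and let $(\xi,\zeta)$ and $(\tilde\xi,\tilde\zeta)$ be the critical points for $\gamma j$ and $\tilde\gamma\tilde\jmath$. Since $\partial_\zeta\partial_{\xi'}E_{2l+2}=O(K^{-11})$, \eqref{dcrit} gives
\begin{equation}\label{diff}
|F_{\gamma j}'(\xi')-F_{\tilde\gamma\tilde\jmath}'(\xi')|\approx K^{-1}|\zeta-\tilde\zeta| .
\end{equation}

Suppose that $j\ne\tilde\jmath$. At $\xi'=0$, part (b) gives $|\zeta-\tilde\zeta|\ge\frac12-\frac2{25}$. By \eqref{dcrit}, $\zeta-\tilde\zeta$ varies by $O(K^{-1/2})$ over $I$. So \eqref{diff} is $\gtrsim K^{-1}$, as required.

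Suppose that $j=\tilde\jmath$. The gradient of $\Psi_{\tilde\gamma j}$ vanishes at $(\tilde\xi,\tilde\zeta)$, and at $(\xi,\zeta)$ it equals $(D,0)$, where $D=F_{\tilde\gamma}'(\xi)-F_\gamma'(\xi)$. Integrating the Hessian between the two points yields
\[
\zeta-\tilde\zeta=\bigl((Q^{-1})_{21}+O(K^{-1})\bigr)D,\qquad (Q^{-1})_{21}=\frac{1+2\eps}{4\eps}.
\]
So \eqref{diff} is $\gtrsim K^{-1}|D|$, which completes the induction.
\end{proof}

We now let the $\omega_i$ be independent random variables with a fixed density in $C_c^\infty((-1,1))$. Let $i$ be odd. Where $W=1$, integration by parts in $\omega_i$ shows that the mean of \eqref{ctilde} is negligible. Where $W=0$, the exponential equals $1$. Using Lemma \ref{refl}(b), we obtain symbols $c_{i,j}$ such that
\begin{equation}\label{mean}
\E\,\tilde c_i=\sum_{j=1}^Jc_{i,j}+\text{negligible}.
\end{equation}
Here $c_{i,j}$ is supported where $|\xi+\xi'-j|\le\frac14$. Moreover $|c_{i,j}|\gtrsim1$ when $|\xi+\xi'-j|\le\frac18$ and $|\xi|,|\xi'|\le K$.

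We claim that for each word $\gamma$ of length $l$ there is a wave $U_\gamma$ with the following property:
\begin{equation}\label{Ugamma}
\begin{gathered}
K^{l/2}U_\gamma\ \text{ is a beam on side $2l$ with phase }\phi_\gamma,\\
\text{and its symbol satisfies }|a_\gamma|\gtrsim1\text{ for }|\xi|\le J.
\end{gathered}
\end{equation}
This holds for $U_\emptyset$. Assume it for $\gamma$, and let $i=2l+1$. Then
\[
\phi_\gamma''+\partial_\xi^2g_i=-\tfrac12+V''+o(1),\qquad \partial_\xi\partial_{\xi'}g_i=\tfrac12+V''+o(1).
\]
So the critical point is a bi-Lipschitz function of $\xi'$, and \eqref{isbeam} holds for every $\omega_i$. By \eqref{mean}, up to a negligible error,
\[
\E\,\cR_i^\omega U_\gamma=\sum_{j=1}^JU_\gamma^j ,
\]
where $U_\gamma^j$ is formed with $c_{i,j}$ in place of $\tilde c_i$. In this term we may replace $V$ by $\frac\eps2(\sigma-j)^2$. After discarding a negligible error, $K^{l/2}U_\gamma^j$ is a beam on side $i$. We call its variable $\zeta$.

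Now reflect $U_\gamma^j$ in mirror $i+1$. The second derivative in $\zeta$ of the phase is the Schur complement
\[
\det Q/Q_{11}+O(K^{-1})=4\eps/(1-2\eps)+O(K^{-1}),
\]
so \eqref{sp} applies again, and the new phase is $\phi_{\gamma j}$. On the support of the new symbol, the critical point of \eqref{Psi} satisfies $|\xi|\lesssim K$ and $|\xi+\zeta-j|\le\frac14$. The equation $\partial_\xi\Psi_{\gamma j}=0$ then gives $|\xi-\zeta|\lesssim1$, and $\partial_\zeta\Psi_{\gamma j}=0$ gives $|\xi'|\lesssim K$. Thus \eqref{isbeam} holds, with $d_{i+1}=K^{-1}$. We let $U_{\gamma j}$ be $\cR_{i+1}U_\gamma^j$ with the negligible error removed.

If $|\xi'|\le J$, Lemma \ref{phases}(b) gives $|\xi|,|\zeta|\le J$ and $|\xi+\zeta-j|\le\frac18$. The leading terms in both applications of \eqref{sp} are then bounded below. This proves \eqref{Ugamma} for $\gamma j$.

Set
\[
\cU_{2l}=\sum_{|\gamma|=l}U_\gamma,\qquad \cU_{2l+1}=\sum_{|\gamma|=l}\ \sum_{j=1}^JU_\gamma^j,\qquad \cU=\cU_{2N}.
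\]
These waves do not depend on $\omega$. Each sum has at most $K^N$ terms, so negligible errors remain negligible when summed.

Let $\Omega$ be admissible for $\Gamma^\omega$. Let $u^\omega$ and $v^\omega$ be the solutions of the wave equation in $\Omega$, with the boundary condition, specified as follows. The solution $u^\omega$ has the Cauchy data of $\chi_0U_\emptyset$ at time $0$, and $v^\omega$ has the Cauchy data of $\chi_{2N}\cU$ at time $t_{2N}$.

\begin{lemma}\label{average}
The number $[u^\omega,v^\omega]$ depends only on $\omega$, and not on the admissible domain. Up to a negligible error,
\[
\E\,[u^\omega,v^\omega]=[\,\cU,\cU\,]_{\R^n},
\]
where the pairing on the right is taken over $\R^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{geom}(a) and finite speed of propagation, for $0\le t\le t_{2N}$ the function $v^\omega(t)$ is supported in $\{x_1\ge t-\theta\}$, and within distance $1$ of $X_0$. Suppose that two admissible domains, possibly for different $\omega$, agree in the ball of radius $2$ about $X_0$ near the set
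\[
t_i-\theta\le x_1\le t_{2N}+\theta .
\]
Then the two versions of $v$ solve the same boundary problem on $\{x_1<t+\theta,\ t_i\le t\le t_{2N}\}$, with the same final data. By the energy inequality on these half-spaces, they coincide there.

Consequently, the Cauchy data of $v^\omega$ on the support of $\chi_i(t_i,\cdot)$ depend only on those $\omega_j$ with $j>i$. The dependence is continuous, since we may fix the domain away from the mirrors and obtain a smooth family. The case $i=0$ gives the first assertion.

For the second, apply Lemma \ref{slab} to each beam in $\cU_{i-1}$. The wave $\cR_i^\omega\cU_{i-1}$ depends on $\omega_i$ alone, so it is independent of the Cauchy data of $v^\omega$ just described. Up to negligible errors, therefore,
\[
\E\,[\chi_{i-1}\cU_{i-1},v^\omega](t_{i-1})=\E\,[\chi_i\cR_i^\omega\cU_{i-1},v^\omega](t_i)=\E\,[\chi_i\cU_i,v^\omega](t_i).
\]
We chain these identities for $i=1,\dots,2N$, and use Lemma \ref{loc} at the last step.
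\end{proof}

\section{Lower bounds}

In this section all words have length $N$. Fix $T\in[2^{-m},1]$, and let $B\subset\Omega$ be the ball of radius $2\varrho$ about $Z_{2N}(T)$. We first show that at time $T$ the fronts of the $U_\gamma$ overlap very little.

\begin{lemma}\label{overlap}
There are functions $0\le w_\gamma\le1$ on $B$ such that, at time $T$,
\begin{gather}
|U_\gamma|+\la^{-1}|\partial_tU_\gamma|\lessapprox\theta^{-m/2}\la^{-n/2}\,w_\gamma\quad\text{on }B,\label{point}\\
\sum_{\gamma\ne\tilde\gamma}\int_Bw_\gamma w_{\tilde\gamma}\lessapprox\theta^{2m}.\label{cross}
\end{gather}
\end{lemma}

\begin{proof}
Let $S_\gamma$ correspond to $\phi_\gamma$ by \eqref{S}. Let $|x-Z_{2N}(T)|\le10\varrho$, and let $\alpha=\alpha_{2N}+r\xi$ with $\xi\in I$. Then
\[
\partial_\alpha^2\bigl(x\cdot e(\alpha)+S_\gamma(\alpha)\bigr)=-x\cdot e(\alpha)+\ell\phi_\gamma''=-(T-2N\ell)+o(1),
\]
which is comparable to $-1$. The first derivative at $\alpha_{2N}$ is $O(\varrho)$. So there is a unique critical point $\alpha_\gamma(x)$ in this range, and it has $|\xi|\lesssim K^{5/4}$. Let $\tau_\gamma(x)$ be the critical value. Then $\nabla\tau_\gamma=e(\alpha_\gamma)$.

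The critical value in $\eta$ of $z\cdot\eta-T\langle\eta\rangle$ is $-\sqrt{T^2-|z|^2}$. We apply stationary phase in the $n-1$ variables $(\xi,\eta/r)$, with large parameter $kr^2$, and then integrate by parts twice in $k$. This bounds the left side of \eqref{point} by $\theta^{-C}K^{-N/2}\la^{-(n-1)/2}w_\gamma$, where
\[
w_\gamma=\Bigl(1+\la\bigl|\tau_\gamma(x)-\sqrt{T^2-|z|^2}\bigr|\Bigr)^{-2}.
\]
Since $K^N=\la\theta^m$, this is \eqref{point}.

Suppose that $\gamma$ and $\tilde\gamma$ last differ in position $i$. By Lemma \ref{phases}(c), $|S_\gamma'-S_{\tilde\gamma}'|\gtrsim rK^{i-N-1}$. The second derivative computed above is bounded, so
\[
|\alpha_\gamma(x)-\alpha_{\tilde\gamma}(x)|\gtrsim rK^{i-N-1}.
\]
Both angles are $O(\theta)$. For fixed $z$ we may therefore use $(\tau_\gamma,x_2)$ as coordinates. Each level curve of $\tau_\gamma$ that meets the disc of radius $2\varrho$ is a graph over the $x_2$ range of that disc, and this graph stays in the disc of radius $10\varrho$. Along it, $\tau_{\tilde\gamma}$ is monotone, with derivative $\gtrsim rK^{i-N-1}$ in modulus. Hence
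\[
\int_Bw_\gamma w_{\tilde\gamma}\lessapprox\la^{-2}K^{N-i}.
\]
There are at most $K^N$ words $\gamma$, and for each $\gamma$ and $i$ there are at most $K^i$ such words $\tilde\gamma$. The sum is thus $\lessapprox\la^{-2}K^{2N}=\theta^{2m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
Since $\partial_tU_\gamma=-i|D|U_\gamma$, Plancherel's theorem and \eqref{Ugamma} give
\[
\tfrac1{2i}\,[U_\gamma,U_\gamma]_{\R^n}=\bigl\langle|D|U_\gamma,U_\gamma\bigr\rangle\gtrapprox K^{-N}\la^{1-n}.
\]
There are $J^N\gtrsim K^N$ words. The pairings $[U_\gamma,U_{\tilde\gamma}]_{\R^n}$ are constant in time. By Lemmas \ref{loc} and \ref{overlap}, those with $\gamma\ne\tilde\gamma$ have a sum of modulus $\lessapprox\theta^m\la^{1-n}$. For large $m$ we conclude that $|[\,\cU,\cU\,]_{\R^n}|\gtrapprox\la^{1-n}$. By Lemma \ref{average}, we can now fix $\omega$ so that
\begin{equation}\label{big}
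|[u^\omega,v^\omega]|\gtrapprox\la^{1-n}.
\end{equation}
This choice depends neither on $T$ nor on the admissible domain. We drop $\omega$ from the notation.

Let $(f_0,\la f_1)$ be the Cauchy data of $u$ at time $0$, so that $f_0,f_1\in C_c^\infty(\Omega)$. At that time the full phase of $U_\emptyset$ is $\Xi\cdot((x,z)-X_0)$, and the remaining factors are smooth at scale $\la r$ in $\Xi$. Thus, for every multi-index $j$,
\[
|\partial^jf_0|+|\partial^jf_1|\lessapprox\la^{|j|}\bigl(1+\la r|(x,z)-X_0|\bigr)^{-n-1}.
\]
For large $m$ and $K$, both $f_0$ and $f_1$ therefore satisfy \eqref{data}.

Put $u^\sharp=|u(T)|+\la^{-1}|\partial_tu(T)|$. The function $\partial_tU_\emptyset(0)$ has norm $\lessapprox\la^{-n/2}$ in $H^{-1}(\R^n)$, and $\|\chi_0\|_{C^1}\lessapprox1$. So $\la f_1$ has norm $\lessapprox\la^{-n/2}$ in the dual of $H^1(\Omega)$. The spectral theorem then gives
\begin{equation}\label{L2}
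\|u^\sharp\|_{L^2(\Omega)}\lessapprox\la^{-n/2}.
\end{equation}

Let $M=\sum_\gamma w_\gamma$. Since $w_\gamma\le1$, we have $M^2\le M+\sum_{\gamma\ne\tilde\gamma}w_\gamma w_{\tilde\gamma}$. Where $M>2$, the first term on the right is at most $M^2/2$. Hence \eqref{cross} yields
\begin{equation}\label{mult}
\|M\,\mathbf 1_{\{M>2\}}\|_{L^2(B)}\lessapprox\theta^m .
\end{equation}

By Lemmas \ref{geom}(b) and \ref{loc}, the Cauchy data of $v-\chi_{2N}\cU$ are negligible in $H^1\times L^2$ for $t_{2N}\le t\le1$. We evaluate the pairing in \eqref{big} at time $T$, and use \eqref{point}, \eqref{L2} and \eqref{mult}. This gives
\[
\la^{-n}\lessapprox\theta^{-m/2}\la^{-n/2}\int_Bu^\sharp M\lessapprox\theta^{-m/2}\la^{-n/2}\,\|u^\sharp\|_{L^1(B)}+\theta^{m/2}\la^{-n}.
\]
The power of $\theta$ hidden in $\lessapprox$ does not depend on $m$. For large $m$ the last term can thus be absorbed, and
\begin{equation}\label{L1}
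\|u^\sharp\|_{L^1(B)}\gtrapprox\theta^{m/2}\la^{-n/2}.
\end{equation}

It remains to pass from $u$ to $\cos(TP)$. We have
\[
2\cos(TP)f_0=u(T)+u(-T),\qquad 2\la\cos(TP)f_1=(\partial_tu)(T)+(\partial_tu)(-T).
\]
By Lemmas \ref{geom} and \ref{loc}, the Cauchy data of $u$ at time $-K^{-1}$ are supported in $\{x_1\le-K^{-1}+\theta\}$, up to a negligible error in $H^1\times L^2$. By finite speed of propagation, its data at time $-T$ are supported in $\{x_1\le T-2K^{-1}+\theta\}$, up to such an error. This half-space is disjoint from $B$, on which $x_1\ge T-\theta$. It now follows from \eqref{L1} that $f_0$ or $f_1$ satisfies \eqref{lower}, once $m$ and $K$ are large.
\end{proof}

\section{Application to local smoothing}

We prove Theorem \ref{lsthm}. In this section constants depend only on $\Omega$ and the exponents.

Assume \eqref{ls}. Sobolev embedding in $t$, on an interval of length $\tau^{1/2}\le1$, gives
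\[
\|w(1)\|_{L^p(\Omega)}\lesssim\tau^{-1/2p}\bigl(\|w\|_{L^p([0,1]\times\Omega)}+\tau\|\partial_t^2w\|_{L^p([0,1]\times\Omega)}\bigr).
\]
Take $w=\cos(tP)e^{-\tau\JP^2}f$. The heat semigroup is analytic on $L^p$, so $\JP^ae^{-\tau\JP^2}$ has norm $O(\tau^{-a/2})$ for $a\ge0$. Applying \eqref{ls} to $w$ and to $\partial_t^2w$, we find
\[
\|\cos(P)e^{-\tau\JP^2}f\|_{L^p}\lesssim\tau^{-(s+1/p)/2}\|f\|_{L^p},\qquad0<\tau\le1 .
\]
For $\tau\ge1$ the left side is $O(e^{-\tau})\|f\|_{L^p}$, by the semigroup property. Integrating against $\tau^{a/2-1}d\tau$ shows that $\cos(P)\JP^{-a}$ is bounded on $L^p$ for every $a>s+\frac1p$. Theorem \ref{main} then forces $s+\frac1p\ge n(\frac12-\frac1p)$.

For the converse we use the Strichartz estimates of Blair, Smith and Sogge \cite{BSS09}, with equal exponents in time and space. They state that on a compact manifold with smooth boundary, under either boundary condition,
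\[
\|\cos(tP)f\|_{L^p([0,1]\times\Omega)}\lesssim\|\JP^sf\|_{L^2(\Omega)},\qquad s=\frac n2-\frac{n+1}p,
\]
provided that $\max\bigl(4,\frac{2(n+2)}{n-1}\bigr)\le p<\infty$. Since $L^p(\Omega)\subset L^2(\Omega)$, this gives \eqref{ls} for that value of $s$, and hence for all larger ones. \qed

\end{document}
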